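\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tp}{{}^{t}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Fat points on general polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

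\begin{document}

\begin{abstract}
We solve the interpolation problem for a general polarized abelian variety $(X,L)$ of type $(1,\dots,1,d)$. In every dimension, any number of general points with any multiplicities impose the expected number of conditions on $|L|$, and a general divisor satisfying these conditions has ordinary singularities at the points. For double points we obtain the expected number of conditions for every polarization type. Thus a general polarized abelian variety has no defective secant variety.
\end{abstract}

\maketitle

\section{Introduction}

All varieties below are complex.

Let $L$ be a line bundle on a smooth projective variety $X$ of dimension $g$. To have multiplicity at least $m$ at a given point amounts to $\binom{m+g-1}{g}$ linear conditions on a section of $L$. For points $x_1,\dots,x_k\in X$ and positive integers $m_1,\dots,m_k$, we say that the union of fat points $Z=\sum_j m_jx_j$ has \emph{maximal rank} if
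\begin{equation}\label{eq_ev}
H^0(X,L)\longrightarrow \bigoplus_{j=1}^k L\otimes \calo_X/\mathfrak{m}_{x_j}^{m_j}
\end{equation}
is injective or surjective. The interpolation problem asks whether this happens when the points are general. For double points in projective space, the answer is due to J.~Alexander and A.~Hirschowitz.

\begin{thm}[\cite{AH95}]\label{thm_AH}
A union of $k$ general double points of $\PP^g$ has maximal rank for $\calo(n)$, unless $n=2$ and $2\leq k\leq g$, or $(g,n,k)$ is one of $(2,4,5)$, $(3,4,9)$, $(4,3,7)$, $(4,4,14)$.
\end{thm}

Much less is known for arbitrary multiplicities. On $\PP^2$ the answer is predicted by the Segre--Harbourne--Gimigliano--Hirschowitz conjecture (see \cite{Cil01}), and on general K3 surfaces by a conjecture of C.~De Volder and A.~Laface \cite{DVL05}. On an arbitrary variety, general fat points of bounded multiplicity have maximal rank for high powers of an ample line bundle \cite{AH00}, but this gives no information on the line bundle itself. We study the problem on abelian varieties.

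\begin{ques}\label{ques}
Let $(X,L)$ be a general polarized abelian variety of type $(d_1,\dots,d_g)$. Does a union of general fat points have maximal rank?
\end{ques}

Our first result answers this question completely for the type $(1,\dots,1,d)$, with no restriction on the dimension, the degree, the number of points or the multiplicities. It also describes the resulting singularities. A point of multiplicity $m$ on a divisor is called \emph{ordinary} if its projectivized tangent cone is a smooth hypersurface of degree $m$.

\begin{thm}\label{thm_fat}
Let $g\geq 2$ and $d,m_1,\dots,m_k\geq 1$ be integers, and put $\ell=\sum_{j=1}^k\binom{m_j+g-1}{g}$. For a general polarized abelian $g$-fold $(X,L)$ of type $(1,\dots,1,d)$ and general points $x_1,\dots,x_k\in X$, the following hold.
\begin{enumerate}
\item $h^0(X,L\otimes\mathfrak{m}_{x_1}^{m_1}\cdots\mathfrak{m}_{x_k}^{m_k})=\max\{0,d-\ell\}$.
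\item If $\ell<d$, the divisor of a general section in this space has an ordinary point of multiplicity exactly $m_j$ at $x_j$ for every $j$.
\end{enumerate}
\end{thm}

Our second result is the counterpart of Theorem~\ref{thm_AH}. It holds for all types and has no exceptional cases.

\begin{thm}\label{thm_double}
On a general polarized abelian variety of any type $(d_1,\dots,d_g)$, a union of any number of general double points has maximal rank.
\end{thm}

These theorems have consequences for secant varieties. Put $d=d_1\cdots d_g=h^0(L)$, and let $Y\subset\PP^{d-1}$ be the closure of the image of the rational map given by $|L|$. We write $\sigma_k(Y)$ for the closure of the union of the linear spans of $k$ points of $Y$.

\begin{cor}\label{cor_secant}
Let $(X,L)$ be general of type $(d_1,\dots,d_g)$ with $g\geq 2$, and let $k\geq 1$.
\begin{enumerate}
\item $\dim\sigma_k(Y)=\min\{d,k(g+1)\}-1$.
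\item If the type is $(1,\dots,1,d)$ and $k(g+1)<d$, a general point of $\sigma_k(Y)$ lies in the span of a unique set of $k$ points of $Y$.
\end{enumerate}
\end{cor}

For the type $(2,\dots,2)$, part (1) says that general Kummer varieties are never secant defective. We do not settle Question~\ref{ques} for higher multiplicities and arbitrary types. Some restriction is needed there: the answer is negative for a single point of multiplicity $18$ on a surface of type $(13,13)$ (Example~\ref{ex_special}). Remark~\ref{rem_related} compares our results with earlier ones.

\vspace{2mm}
We now outline the proofs. By semicontinuity, one example is enough for each statement. Following O.~Debarre, K.~Hulek and J.~Spandaw \cite{DHS94}, we let a $(g-1)\times(g-1)$ block of the period matrix tend to infinity, so that an elliptic curve $E$ remains. For the type $(1,\dots,1,d)$, a section of $L$ is then a Fourier series in $g-1$ variables whose coefficients are translates of a single theta function $f$ of degree $d$ on $E$.

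On the limit variety of \cite{DHS94} only $2^{g-1}$ terms of this series survive, which is too few to detect jets of high order. We therefore take the limit of the linear conditions themselves, and rescale each one separately. Newton interpolation gives a basis of the conditions in which each member picks out one Fourier coefficient. In the limit, a fat point of $X$ becomes an effective divisor of the same length on $E$, and Riemann--Roch gives Theorem~\ref{thm_fat} (1). The rates at which the conditions are rescaled control the tangent cones, and this gives (2).

For other types, the same limit removes the entries $d_i=1$ at the cost of some additional simple points. A further degeneration reduces Theorem~\ref{thm_double} to a theorem of A.~Laface and E.~Postinghel \cite{LP13} on products of projective lines. Their theorem has exceptions, and we treat these by degenerating to an elliptic curve again.

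\vspace{2mm}
Section~\ref{sec_prelim} sets up the families of theta functions, and Section~\ref{sec_limit} computes the limits of fat points. Theorem~\ref{thm_fat} is proved in Section~\ref{sec_cyclic}. Theorem~\ref{thm_double} and Corollary~\ref{cor_secant} are proved in Section~\ref{sec_any}. The Appendix discusses higher multiplicities on surfaces with non-primitive polarizations.

\section{Preliminaries}\label{sec_prelim}

We write $\N=\{0,1,2,\dots\}$ and $\ee(s)=\exp(2\pi\sqrt{-1}\,s)$. For multi-indices, $|\beta|=\sum_i\beta_i$, and $\beta'\geq\beta$ means that $\beta'_i\geq\beta_i$ for all $i$. The standard basis vectors are denoted by $e_i$. We identify a type $D=(d_1,\dots,d_g)$, where $d_1|\cdots|d_g$, with the corresponding diagonal matrix.

Fix $D$ and $m_1,\dots,m_k$. We use the map \eqref{eq_ev} also when some of the points coincide.

\begin{lem}\label{lem_open}
Let $(X,L,x_1,\dots,x_k)$ be a polarized abelian variety of type $D$ with $k$ points.
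\begin{enumerate}
\item[(i)] The rank of \eqref{eq_ev} for a general such tuple is at least its rank for the given one.
\item[(ii)] Suppose that \eqref{eq_ev} is surjective, and that the divisor of some section has an ordinary point of multiplicity $m_j$ at each $x_j$. Then for a general tuple, a general section in the kernel of \eqref{eq_ev} has the same property.
\end{enumerate}
\end{lem}

\begin{proof}
The moduli space of polarized abelian varieties of type $D$ is irreducible \cite[Chapter 8]{BL04}, and two line bundles defining the same polarization differ by a translation. Hence all tuples occur in an algebraic family over an irreducible variety. Over this variety \eqref{eq_ev} is a map of vector bundles, which gives (i). Where the map is surjective, its kernel is a vector bundle. The property in (ii) is the non-vanishing of $k$ discriminants, so it defines an open subset of the irreducible total space of this bundle.
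\end{proof}

Let $\mathfrak{H}_g$ be the Siegel upper half space. For $\tau\in\mathfrak{H}_g$, the torus $\C^g/(\tau\Z^g+D\Z^g)$ carries a line bundle of type $D$ whose sections have the basis
\begin{equation}\label{eq_theta}
\theta_a(z)=\sum_{n\in a+\Z^g}\ee\left(\tfrac12\,\tp n\tau n+\tp nz\right),\qquad a\in D^{-1}\Z^g/\Z^g
\end{equation}
(see \cite[Chapter 8]{BL04}).

Write $g=h+r$ with $h,r\geq1$, and put
\[
D_0=(d_1,\dots,d_h),\qquad D'=(d_{h+1},\dots,d_g),\qquad G=\Z^h/D_0\Z^h.
\]
The class of $\alpha\in\Z^h$ in $G$ is denoted by $[\alpha]$. Choose $\tau'\in\mathfrak{H}_r$. Let $(X',L')$ be the associated polarized abelian variety of type $D'$, and regard $V'=H^0(X',L')$ as a space of functions on $\C^r$. Choose also a complex $r\times h$ matrix $\eta$ and a positive definite real symmetric $h\times h$ matrix $Q$, and write $Q(v)=\tp vQv$. For large real $t$, the matrix
\[
\tau_t=\begin{pmatrix}\dfrac{\sqrt{-1}\,t}{\pi}D_0QD_0 & D_0\,\tp\eta\\[2mm] \eta D_0&\tau'\end{pmatrix}
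\]
belongs to $\mathfrak{H}_g$. Let $(X_t,L_t)$ be the associated polarized abelian variety of type $D$. On its universal cover we use the coordinates $(u,w)\in\C^h\times\C^r$ defined by $z=(D_0u/(2\pi\sqrt{-1}),w)$.

\begin{lem}\label{lem_expansion}
There is an isomorphism $\bigoplus_{b\in G}V'\to H^0(X_t,L_t)$ which sends $f=(f_b)_{b\in G}$ to
\[
\Phi_tf(u,w)=\sum_{\alpha\in\Z^h}\exp\left(-tQ(\alpha)+\tp\alpha u\right)f_{[\alpha]}(w+\eta\alpha).
\]
\end{lem}

\begin{proof}
Write $n=(D_0^{-1}\alpha,n')$ in \eqref{eq_theta}. The corresponding term is
\[
\exp\left(-tQ(\alpha)+\tp\alpha u\right)\ee\left(\tfrac12\,\tp n'\tau'n'+\tp n'(w+\eta\alpha)\right).
\]
Summing first over $n'$, we see that $\Phi_t$ takes the bases \eqref{eq_theta} of the summands $V'$ to the basis \eqref{eq_theta} of $H^0(X_t,L_t)$.
\end{proof}

\section{Limits of fat points}\label{sec_limit}

By Lemma~\ref{lem_expansion}, conditions on sections of $L_t$ are linear forms on the fixed finite-dimensional space $\bigoplus_{b\in G}V'$. Here we compute their limits as $t\to\infty$. For $\xi\in\R^h$ and $w\in\C^r$, put
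\[
x_t(\xi,w)=(2tQ\xi,w)\in\C^h\times\C^r.
\]
The same symbol denotes the image of this point in $X_t$.

\begin{lem}\label{lem_limit}
Let $\alpha_0\in\Z^h$, and let $p$ be a polynomial in $h$ variables with $p(\alpha_0)=1$. Assume that $Q(\alpha-\xi)>Q(\alpha_0-\xi)$ for every $\alpha\in\Z^h\setminus\{\alpha_0\}$ with $p(\alpha)\neq0$. Then for all $\gamma\in\N^r$ and all $f$,
\[
\lim_{t\to\infty}e^{t(Q(\alpha_0-\xi)-Q(\xi))}\,\bigl(p(\partial_u)\partial_w^\gamma\Phi_tf\bigr)(x_t(\xi,w))=(\partial^\gamma f_{[\alpha_0]})(w+\eta\alpha_0).
\]
\end{lem}

\begin{proof}
The expression under the limit equals
\[
\sum_{\alpha\in\Z^h}p(\alpha)\,e^{-t(Q(\alpha-\xi)-Q(\alpha_0-\xi))}\,(\partial^\gamma f_{[\alpha]})(w+\eta\alpha).
\]
The absolute value of each term with $\alpha\neq\alpha_0$ decreases to zero. By the functional equation of theta functions and Cauchy's estimates, $|(\partial^\gamma f_{[\alpha]})(w+\eta\alpha)|\leq Ce^{C\|\alpha\|^2}$ with $C$ independent of $\alpha$. So the series converges absolutely for one large $t$, and dominated convergence applies.
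\end{proof}

We say that the fat point $m\,x_t(\xi,w)$ \emph{tends to} a list of linear forms if the span of the forms
\[
f\mapsto(\partial_u^\beta\partial_w^\gamma\Phi_tf)(x_t(\xi,w)),\qquad |\beta|+|\gamma|<m,
\]
contains forms converging to those in the list. Rank can only drop in a limit. Hence, for several fat points and large $t$, the rank of \eqref{eq_ev} is at least the rank of all the limit forms taken together.

Enumerate the integers by their distance from $1/4$:
\[
(n_0,n_1,n_2,n_3,n_4,\dots)=(0,1,-1,2,-2,\dots),\qquad |n_i-\tfrac14|=\frac{2i+1}{4}.
\]
Put $\xi_0=(\frac14,\dots,\frac14)\in\R^h$. For $\beta\in\N^h$, define
\[
n_\beta=(n_{\beta_1},\dots,n_{\beta_h}),\qquad \omega(\beta)=Q(n_\beta-\xi_0),\qquad
p_\beta(\alpha)=\prod_{i=1}^h\ \prod_{s<\beta_i}\frac{\alpha_i-n_s}{n_{\beta_i}-n_s}.
\]
The map $\beta\mapsto n_\beta$ is a bijection $\N^h\to\Z^h$. The Newton polynomial $p_\beta$ is a nonzero multiple of $\alpha^\beta$ plus terms of lower degree. It satisfies $p_\beta(n_\beta)=1$, and $p_\beta(n_{\beta'})=0$ unless $\beta'\geq\beta$. When $Q$ is the identity matrix $I$, we have
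\begin{equation}\label{eq_omega}
\omega(\beta)=\frac1{16}\sum_{i=1}^h(2\beta_i+1)^2.
\end{equation}

\begin{prop}\label{prop_fat}
Let $m\geq1$, and let $Q$ be sufficiently close to $I$, depending on $m$. For $v\in\Z^h$ and $|\beta|\leq m$, the hypothesis of Lemma~\ref{lem_limit} holds with
\[
\xi=v+\xi_0,\qquad\alpha_0=v+n_\beta,\qquad p(\alpha)=p_\beta(\alpha-v).
\]
In particular, the fat point $m\,x_t(v+\xi_0,w)$ tends to the forms
\[
f\mapsto(\partial^\gamma f_{[v+n_\beta]})(w+\eta(v+n_\beta)),\qquad|\beta|+|\gamma|<m.
\]
\end{prop}

\begin{proof}
We need $\omega(\beta')>\omega(\beta)$ whenever $|\beta|\leq m$, $\beta'\geq\beta$ and $\beta'\neq\beta$. For $Q=I$ this is clear from \eqref{eq_omega}. For $\frac12I\leq Q\leq 2I$, the inequality is automatic outside a finite set of $\beta'$ which does not depend on $Q$. The remaining finitely many strict inequalities persist near $I$. The last assertion follows from Lemma~\ref{lem_limit}, since $p(\partial_u)\partial_w^\gamma$ has order $|\beta|+|\gamma|$.
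\end{proof}

For double points we will need more freedom in the choice of $Q$ and $\xi$.

\begin{prop}\label{prop_double}
Let $\alpha_0,\dots,\alpha_h\in\Z^h$ be affinely independent. Assume that
\[
Q(\alpha_0-\xi)<Q(\alpha_i-\xi)<Q(\alpha-\xi)
\]
for $1\leq i\leq h$ and all $\alpha\in\Z^h\setminus\{\alpha_0,\dots,\alpha_h\}$. Then the double point $2x_t(\xi,w)$ tends to the values $f_{[\alpha_i]}(w+\eta\alpha_i)$ for $0\leq i\leq h$, together with the first derivatives of $f_{[\alpha_0]}$ at $w+\eta\alpha_0$.
\end{prop}

\begin{proof}
For the values, apply Lemma~\ref{lem_limit} with $\gamma=0$ to the barycentric coordinates of the simplex $\alpha_0,\dots,\alpha_h$. For the derivatives, apply it with $p=1$ and $|\gamma|=1$.
\end{proof}

Now let $r=1$, so that $X'$ is an elliptic curve and $\deg L'=d_g$. In both propositions, the limit conditions say that
\[
f_{[\alpha]}\ \text{ vanishes to order at least }\ \mu(\alpha)\ \text{ at }\ w+\eta\alpha\qquad(\alpha\in\Z^h),
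\]
where $\mu:\Z^h\to\N$ has finite support and does not depend on $w$ or $\eta$. We call $\mu$ the \emph{pattern} of the fat point. In Proposition~\ref{prop_fat} it is given by $\mu(v+n_\beta)=\max\{0,m-|\beta|\}$. In Proposition~\ref{prop_double} it is $2$ at $\alpha_0$ and $1$ at $\alpha_1,\dots,\alpha_h$. In either case $\sum_\alpha\mu(\alpha)$ is the length of the fat point.

\begin{prop}\label{prop_count}
Let $r=1$. Suppose that $k$ fat points have patterns $\mu_1,\dots,\mu_k$ with respect to the same $Q$, and put
\[
\lambda(b)=\sum_{j=1}^k\ \sum_{[\alpha]=b}\mu_j(\alpha)\qquad(b\in G).
\]
If $\lambda(b)\leq d_g$ for all $b$, or $\lambda(b)\geq d_g$ for all $b$, then general fat points with these multiplicities have maximal rank on a general polarized abelian variety of type $D$.
\end{prop}

\begin{proof}
Choose $\eta$ and the last coordinates $w_1,\dots,w_k$ of the points to be general. Then the finitely many points $w_j+\eta\alpha$ with $\mu_j(\alpha)>0$ are distinct in $X'$. So the limit conditions say that each $f_b$ vanishes on an effective divisor $B_b$ of degree $\lambda(b)$. If $B_b\neq0$, its sum in the group $X'$ is a nonconstant function of $(w_1,\dots,w_k)$. Hence $L'(-B_b)$ is nontrivial, and Riemann--Roch gives
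\[
h^0(X',L'(-B_b))=\max\{0,d_g-\lambda(b)\}.
\]
The limit forms therefore have rank $\sum_b\min\{d_g,\lambda(b)\}$. Under our assumption, this is the smaller of $|G|\,d_g=h^0(L_t)$ and the total length $\sum_b\lambda(b)$. Thus \eqref{eq_ev} has maximal rank on $X_t$ for large $t$, and we conclude by Lemma~\ref{lem_open} (i).
\end{proof}

\section{On fat points for polarizations of type $(1,\dots,1,d)$}\label{sec_cyclic}

In this section $D=(1,\dots,1,d)$ and $h=g-1$. The group $G$ is trivial, so a section of $L_t$ is determined by a single theta function $f$ of degree $d$ on the elliptic curve $X'$.

\begin{ex}
For $g=2$, a point of multiplicity $4$ tends to the condition that $f$ vanishes on the divisor
\[
4\,(w)+3\,(w+\eta)+2\,(w-\eta)+(w+2\eta)
\]
of degree $10$.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm_fat} (1)]
Take $Q=I$, and give each point the pattern of Proposition~\ref{prop_fat} with $v=0$. Since $G$ has one element, the assumption of Proposition~\ref{prop_count} is automatically satisfied.
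\end{proof}

To study the tangent cones we perturb $Q$. Put $M=\max_jm_j$, and choose $Q$ with the following properties.
\begin{enumerate}
\item[(a)] Proposition~\ref{prop_fat} holds for $m=M$.
\item[(b)] Every strict inequality $\omega(\beta^1)+\omega(\beta^2)<\omega(\beta^3)+\omega(\beta^4)$ with all $|\beta^i|\leq M$ which holds for $I$ also holds for $Q$.
\item[(c)] The entries $Q_{ij}$ with $i\leq j$ are linearly independent over $\Q$.
\end{enumerate}
This is possible because (a) and (b) hold near $I$, while (c) holds on a dense set. The next lemma is proved by the dominant-term argument familiar from Viro's patchworking.

\begin{lem}\label{lem_smooth}
Let $1\leq m\leq M$, and put $\hat\beta=(\beta,m-|\beta|)\in\N^g$ for $|\beta|\leq m$. Consider forms
\[
H_t(y)=\sum_{|\beta|\leq m}a_\beta(t)\,y^{\hat\beta}
\]
in $g$ variables such that each $e^{t\omega(\beta)}a_\beta(t)$ has a finite nonzero limit as $t\to\infty$. Then $H_t$ defines a smooth hypersurface in $\PP^{g-1}$ for large $t$.
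\end{lem}

\begin{proof}
Assume that, along a sequence $t\to\infty$, all partial derivatives of $H_t$ vanish at some $y_t\neq0$. Put $T_\beta=a_\beta(t)y_t^{\hat\beta}$. These numbers are not all zero, since the $m$-th power of each variable occurs in $H_t$. Rescale $y_t$ so that $\max_\beta|T_\beta|=1$, and pass to a subsequence along which every $T_\beta$ converges. Let $S$ be the nonempty set of those $\beta$ for which the limit is nonzero.

The equations $y_i\,\partial H_t/\partial y_i=0$ give $\sum_\beta T_\beta\hat\beta=0$. In the limit, the vectors $\hat\beta$ with $\beta\in S$ are linearly dependent. Equivalently, $S$ is affinely dependent.

\begin{claim}\label{claim_cube}
If $\beta,\beta'\in S$, then $|\beta_i-\beta'_i|\leq1$ for all $i$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim_cube}]
Suppose $\beta_i\geq\beta'_i+2$. If $|\beta'|<m$, put $\delta=e_i$. If $|\beta'|=m$, there is an index $j$ with $\beta'_j>\beta_j$, and we put $\delta=e_i-e_j$. In both cases $\beta-\delta$ and $\beta'+\delta$ are multi-indices of size at most $m$. The strict convexity of $s\mapsto(2s+1)^2$, together with \eqref{eq_omega} and (b), gives
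\[
\omega(\beta-\delta)+\omega(\beta'+\delta)<\omega(\beta)+\omega(\beta').
\]
Therefore
\[
\left|\frac{T_{\beta-\delta}T_{\beta'+\delta}}{T_\beta T_{\beta'}}\right|=\left|\frac{a_{\beta-\delta}(t)\,a_{\beta'+\delta}(t)}{a_\beta(t)\,a_{\beta'}(t)}\right|\longrightarrow\infty.
\]
This is impossible: on the left, the numerator is at most $1$ and the denominator has a nonzero limit.
\end{proof}

By the claim, $\beta\mapsto n_\beta$ agrees on $S$ with an invertible affine transformation of $\R^h$. Take a minimal affinely dependent subset $S_0\subset S$. There are nonzero rational numbers $c_\beta$, for $\beta\in S_0$, with $\sum c_\beta\hat\beta=0$. They also satisfy $\sum c_\beta=0$ and $\sum c_\beta n_\beta=0$. We have
\[
\prod_{\beta\in S_0}|T_\beta|^{c_\beta}=\prod_{\beta\in S_0}|a_\beta(t)|^{c_\beta},
\]
and the left side has a finite positive limit. It follows that
\[
0=\sum_{\beta\in S_0}c_\beta\,\omega(\beta)=\sum_{\beta\in S_0}c_\beta\,Q(n_\beta).
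\]
By (c), the rational symmetric matrix $\sum c_\beta\,n_\beta\tp n_\beta$ is zero. Thus $\sum c_\beta P(n_\beta)=0$ for every polynomial $P$ of degree at most two.

Pick distinct $\beta^0,\beta^1\in S_0$. By minimality, the points $n_\beta$ with $\beta\in S_0\setminus\{\beta^0\}$ are affinely independent. So some affine function $P_1$ equals $1$ at $n_{\beta^1}$ and vanishes at the rest of these points. Let $P_2$ be an affine function with $P_2(n_{\beta^1})=1$ and $P_2(n_{\beta^0})=0$. Taking $P=P_1P_2$ gives $c_{\beta^1}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_fat} (2)]
Take $Q$ as above and general $\eta,w_1,\dots,w_k$, and put $x_{j,t}=x_t(\xi_0,w_j)$. The points
\[
q_{j,\beta}=w_j+\eta\,n_\beta\qquad(1\leq j\leq k,\ |\beta|\leq m_j)
\]
are distinct in $X'$. By Proposition~\ref{prop_fat}, the fat points $m_jx_{j,t}$ tend to the condition of vanishing on
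\[
B=\sum_{j,\beta}(m_j-|\beta|)\,(q_{j,\beta}),\qquad\deg B=\ell<d.
\]

No $q_{j,\beta}$ is a base point of $L'(-B)$. This is clear if $d-\ell\geq2$. If $d-\ell=1$, the base point is $c-\sum_j\ell_jw_j$, where $\ell_j=\binom{m_j+g-1}{g}$ and $c$ does not depend on the $w_j$. It differs from every $q_{j,\beta}$ because the $w_j$ are general. Hence some $f\in V'$ vanishes to order exactly $m_j-|\beta|$ at each $q_{j,\beta}$, including those with $|\beta|=m_j$.

The operators $p_\beta(\partial_u)\partial_w^\gamma$ with $|\beta|+\gamma<m_j$ form a basis of the constant coefficient operators of order less than $m_j$. After the rescaling in Lemma~\ref{lem_limit}, they represent \eqref{eq_ev} by a map $A_t:V'\to\C^\ell$. As $t\to\infty$, it converges to the restriction map to $B$, which is surjective. So $A_t$ is surjective for large $t$, and there are $f_t\in\ker A_t$ with $f_t\to f$. Put $F_t=e^{-tQ(\xi_0)}\Phi_tf_t$.

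Fix $j$ and let $|\beta|+\gamma=m_j$. All derivatives of $F_t$ of order less than $m_j$ vanish at $x_{j,t}$. Hence $(\partial_u^\beta\partial_w^\gamma F_t)(x_{j,t})$ is a nonzero constant multiple of $(p_\beta(\partial_u)\partial_w^\gamma F_t)(x_{j,t})$. Since $V'$ is finite-dimensional and $f_t\to f$, Proposition~\ref{prop_fat} and Lemma~\ref{lem_limit} give
\[
e^{t\omega(\beta)}\,(p_\beta(\partial_u)\partial_w^\gamma F_t)(x_{j,t})\longrightarrow f^{(\gamma)}(q_{j,\beta})\neq0.
\]
So the part of degree $m_j$ of the Taylor series of $F_t$ at $x_{j,t}$ satisfies the assumption of Lemma~\ref{lem_smooth}. For large $t$, the divisor of $F_t$ thus has an ordinary point of multiplicity $m_j$ at each $x_{j,t}$. Lemma~\ref{lem_open} (ii) finishes the proof.
\end{proof}

\section{On double points for polarizations of arbitrary type}\label{sec_any}

For integers $c_1,\dots,c_r\geq2$, let $P(c_1,\dots,c_r)$ be the space of polynomials in $y_1,\dots,y_r$ of degree less than $c_i$ in each $y_i$. We use the following classification.

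\begin{thm}[\cite{LP13}]\label{thm_LP}
Let $\rho$ be the number of independent conditions that $k$ general double points of $(\C^\times)^r$ impose on $P(c_1,\dots,c_r)$, and put $d=c_1\cdots c_r$. Then $\rho=\min\{d,k(r+1)\}$, except in the following cases up to permutation, where $a\geq1$:
\[
\begin{array}{c|cccc}
(c_1,\dots,c_r)&(3,2a+1)&(2,2,2a+1)&(3,3,3)&(2,2,2,2)\\ \hline
k&2a+1&2a+1&7&3\\
\rho&d-1&d-1&d-1&d-2
\end{array}
\]
\end{thm}

The simple points produced by Proposition~\ref{prop_fat} are not general, since they are obtained from the double points by common translations. The next lemma shows that this does no harm.

\begin{lem}\label{lem_translate}
With the notation of Theorem~\ref{thm_LP}, let $h\geq0$, and let $q_1,\dots,q_k,\zeta_1,\dots,\zeta_h\in(\C^\times)^r$ be general. The double points at the $q_j$ and the $hk$ simple points $\zeta_iq_j$ together impose $\min\{d,\rho+hk\}$ conditions on $P(c_1,\dots,c_r)$.
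\end{lem}

\begin{proof}
Only finitely many subspaces $U\subset P(c_1,\dots,c_r)$ are spanned by monomials. So we may assume that the simple points $q_1,\dots,q_k$ impose $\min\{k,\dim U\}$ conditions on each of them.

Let $W\subset P(c_1,\dots,c_r)$ be any subspace, possibly depending on the $q_j$. Choose a one-parameter subgroup $\zeta(s)$ of the torus which has distinct weights on the monomials of $P(c_1,\dots,c_r)$. As $s\to0$, the subspaces $\zeta(s)^*W$ converge in the Grassmannian to a subspace spanned by monomials. Hence for general $\zeta$, the points $\zeta q_1,\dots,\zeta q_k$ impose $\min\{k,\dim W\}$ conditions on $W$. Apply this $h$ times, starting from the space of polynomials singular at all the $q_j$.
\end{proof}

\begin{prop}\label{prop_reduction}
Let $D=(1,\dots,1,c_1,\dots,c_r)$ be a type with $h\geq0$ entries equal to $1$, where $r\geq1$ and all $c_i\geq2$. On a general polarized abelian variety of type $D$, the map \eqref{eq_ev} for $k$ general double points has rank at least $\min\{d,\rho+hk\}$.
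\end{prop}

\begin{proof}
Put $D'=(c_1,\dots,c_r)$. It is enough to find $\tau'\in\mathfrak{H}_r$ and $w_j,\eta_i\in\C^r$ such that the double points at the $w_j$ and the simple points $w_j+\eta_i$ impose at least $\min\{d,\rho+hk\}$ conditions on $V'$. For $h=0$ this follows from Lemma~\ref{lem_open} (i). For $h\geq1$, let $\eta$ have columns $\eta_1,\dots,\eta_h$. Then $G$ is trivial, and these conditions are the limit of the double points $2x_t(\xi_0,w_j)$ by Proposition~\ref{prop_fat}. So Lemma~\ref{lem_open} (i) applies again.

Take $\tau'=\sqrt{-1}\,sI$ with $s>0$, and define $\kappa\in\R^r$ by $\kappa_i=(c_i-1)/(2c_i)$. Index the basis \eqref{eq_theta} of $V'$ by the vectors $a$ with $a_i\in\{0,1/c_i,\dots,(c_i-1)/c_i\}$. Since $|a_i-\kappa_i|<1/2$, the vector $a$ is the unique point of $a+\Z^r$ nearest to $\kappa$. Hence, as $s\to\infty$,
\[
e^{\pi s(\|a-\kappa\|^2-\|\kappa\|^2)}\,\theta_a(w-\tau'\kappa)=\sum_{n\in a+\Z^r}e^{-\pi s(\|n-\kappa\|^2-\|a-\kappa\|^2)}\,\ee(\tp nw)\longrightarrow\ee(\tp aw)
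\]
locally uniformly in $w$, and so with all derivatives. In the local coordinates $y_i=\ee(w_i/c_i)$, the limits are the monomials spanning $P(c_1,\dots,c_r)$, and translations of $w$ become multiplications in the torus. Lemma~\ref{lem_translate} now provides the required points for large $s$.
\end{proof}

The cases where Proposition~\ref{prop_reduction} is not sufficient can be handled by Proposition~\ref{prop_count}.

\begin{lem}\label{lem_exceptional}
Theorem~\ref{thm_double} holds for $k$ double points in each of the following cases.
\begin{enumerate}
\item[(i)] $D=(3,d_2)$ and $k=d_2$.
\item[(ii)] $D=(3,3,3)$ and $k=7$.
\item[(iii)] $D=(2,2,2,2)$ and $k=3$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the setting of Section~\ref{sec_limit} with $h=g-1$, and exhibit patterns satisfying the assumption of Proposition~\ref{prop_count}.

\vspace{1mm}\noindent
(i) Here $G=\Z/3\Z$ and $3|d_2$. By Proposition~\ref{prop_fat}, a double point can have the pattern which is $2$ at $v$ and $1$ at $v+1$. Use each of $v=0,1,2$ for $d_2/3$ of the points. Then $\lambda(b)=d_2$ for all $b$.

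\vspace{1mm}\noindent
(ii) Here $G=(\Z/3\Z)^2$. Take $Q=I$ and $\xi=v+\frac14(\epsilon_1,\epsilon_2)$ with $v\in\Z^2$ and $\epsilon_i=\pm1$. Proposition~\ref{prop_double} applies with $\alpha_0=v$ and $\alpha_i=v+\epsilon_ie_i$. Thus $[\alpha_0]$ is arbitrary, and $[\alpha_i]$ can be any class which differs from $[\alpha_0]$ exactly in the $i$-th coordinate. Choose the seven patterns given by the columns of
\[
\begin{array}{c|ccccccc}
{[\alpha_0]}&01&02&10&12&20&21&22\\ \hline
{[\alpha_1]}&11&12&00&22&10&01&02\\
{[\alpha_2]}&00&00&11&11&21&22&20
\end{array}
\]
The first row counts twice. We get $\lambda(22)=4$ and $\lambda(b)=3$ for all other $b$, so $\lambda\geq d_3$ everywhere.

\vspace{1mm}\noindent
(iii) Here $G=(\Z/2\Z)^3$. Take $Q(v)=\sum_iv_i^2+\sum_{i<j}(v_i-v_j)^2$. The function
\[
\sum_iv_i(v_i-1)+\sum_{i<j}(v_i-v_j)(v_i-v_j-1)
\]
is nonnegative on $\Z^3$, and vanishes there exactly at $0$, $e_1$, $e_1+e_2$ and $e_1+e_2+e_3$. It differs by a constant from $Q(v-\xi)$ for some $\xi$. So these four affinely independent points are equidistant from $\xi$ with respect to $Q$, and all other lattice points are farther away. If we move $\xi$ slightly towards any one of the four, that point becomes the unique nearest one and Proposition~\ref{prop_double} applies.

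We may also permute the coordinates and translate by $\Z^3$. Modulo $2$, we can therefore realize any path on the cube $G$ which changes each coordinate once, with any one of its four vertices counted twice. Take the paths
\[
(\underline{000},001,011,111),\qquad(110,\underline{100},101,001),\qquad(\underline{010},110,111,101),
\]
where the underlined vertex counts twice. Then $\lambda(011)=1$ and $\lambda(b)=2$ for all other $b$, so $\lambda\leq d_4$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_double}]
For $g=1$ the statement follows from Riemann--Roch, so let $g\geq2$. Write $D=(1,\dots,1,c_1,\dots,c_r)$ with all $c_i\geq2$, and put $h=g-r$. If $r\leq1$, we apply Theorem~\ref{thm_fat}. Assume $r\geq2$.

If $\rho=\min\{d,k(r+1)\}$, then $\min\{d,\rho+hk\}=\min\{d,k(g+1)\}$, and Proposition~\ref{prop_reduction} gives the result. Otherwise we are in an exceptional case of Theorem~\ref{thm_LP}, where $\rho\geq d-2$ and $k\geq3$. If $h\geq1$, then $\rho+hk>d$, and Proposition~\ref{prop_reduction} shows that \eqref{eq_ev} is injective. Finally let $h=0$. No permutation of $(2,2,2a+1)$ is a type, because of the divisibility condition. The other three cases are covered by Lemma~\ref{lem_exceptional}.
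\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_secant}]
By Terracini's lemma, $\dim\sigma_k(Y)+1$ is the rank of \eqref{eq_ev} for $k$ general double points. So (1) follows from Theorem~\ref{thm_double}.

For (2), we use a criterion of L.~Chiantini and C.~Ciliberto \cite{CC02,CC06}. Let $Y\subset\PP^N$ be an irreducible nondegenerate variety of dimension $g$, with $N\geq k(g+1)$. Suppose that a general hyperplane tangent to $Y$ at $k$ general points cuts out a divisor with isolated singularities at these points. Then a general point of $\sigma_k(Y)$ lies in the span of a unique set of $k$ points of $Y$.

In our situation $\dim Y=g$ by (1), so $X\dashrightarrow Y$ is \'etale at general points. By Theorem~\ref{thm_fat} (2) with all $m_j=2$, the singularities in question are ordinary double points. They are isolated, and the criterion applies.
\end{proof}

\begin{rem}\label{rem_related}
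The following earlier work is the closest to ours.

\vspace{1mm}\noindent
(1) The theorem of \cite{AH00} gives maximal rank for $L^n$ once $n$ is large in terms of $(X,L)$ and a bound on the multiplicities. It needs no generality assumption on $X$. Theorem~\ref{thm_fat} does need one, but it concerns the primitive line bundle itself and allows all multiplicities. For primitive line bundles on abelian surfaces, Th.~Bauer and T.~Szemberg \cite{BS97} study the related problem of higher order embeddings, where the points are arbitrary.

\vspace{1mm}\noindent
(2) A.~T.~Blomenhofer and A.~Casarotti \cite{BC23} prove non-defectivity for invariant varieties in irreducible representations, outside a range around the expected generic rank. When $\dim Y=g$, their result applied to the theta group gives Corollary~\ref{cor_secant} (1) for $|k-d/(g+1)|\geq g+1$. This leaves out the values of $k$ nearest to $d/(g+1)$, from which all other cases follow. Theorem~\ref{thm_double} includes them.

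\vspace{1mm}\noindent
(3) The degeneration to an elliptic curve comes from \cite{DHS94}, where it is used to prove very ampleness for $d>2^g$. The replacement of a fat point by a grid of points in Proposition~\ref{prop_fat} is a theta function version of the distraction of monomial ideals (see \cite{Har66}). Estimating the rank of \eqref{eq_ev} by distributing dominant terms among the points is the principle of J.~Draisma's tropical approach to secant varieties \cite{Dra08}. Limits of theta functions to monomials, as in Proposition~\ref{prop_reduction}, are classical, and they are also used in the recent proof of Nagata's conjecture \cite{Ope26}.
\end{rem}

\appendix

\section{Higher multiplicities on abelian surfaces of other types}

On surfaces, Theorem~\ref{thm_fat} (1) extends to the square of a primitive line bundle, but not to all of its powers.

\begin{prop}
On a general polarized abelian surface of type $(2,d_2)$, every union of general fat points has maximal rank.
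\end{prop}

\begin{proof}
Here $h=1$ and $G=\Z/2\Z$. A point of multiplicity $m$ with the pattern of Proposition~\ref{prop_fat} contributes
\[
(-1)^v\sum_{i=0}^{m-1}(m-i)(-1)^{n_i}
\]
to $\lambda(0)-\lambda(1)$. The signs $(-1)^{n_i}$ repeat the block $+,-,-,+$. Their partial sums repeat $1,0,-1,0$, and the partial sums of the latter repeat $1,1,0,0$. So the contribution is $(-1)^v$ if $m\equiv1,2\pmod4$, and $0$ otherwise. Choose $v=0$ and $v=1$ alternately for the points of the first kind. Then $|\lambda(0)-\lambda(1)|\leq1$, and Proposition~\ref{prop_count} applies.
\end{proof}

\begin{ex}\label{ex_special}
Let $\Theta$ be a symmetric theta divisor on a principally polarized abelian surface $X$, and let $L=\calo_X(13\Theta)$. The even sections of $\calo_X(4\Theta)$ form a space of dimension $10$ by \cite[Corollary 4.6.6]{BL04}. For such a section, vanishing to order $6$ at the origin amounts to at most $1+3+5=9$ conditions. Hence some $C\in|4\Theta|$ has multiplicity at least $6$ at the origin; compare \cite{Ste98}.

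For $x\in X$, let $C_x$ be the translate of $C$ with this singular point at $x$. The line bundle $L(-3C_x)$ is a principal polarization, so it has a nonzero section. Thus $|L|$ contains a divisor of multiplicity at least $18$ at $x$, and \eqref{eq_ev} is not injective for the fat point $18x$. It is not surjective either, since this fat point has length $171$ while $h^0(L)=169$.
\end{ex}

\begin{thebibliography}{DHS94}

\bibitem[AH95]{AH95}
J.~Alexander and A.~Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995), 201--222.

\bibitem[AH00]{AH00}
J.~Alexander and A.~Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. \textbf{140} (2000), 303--325.

\bibitem[BS97]{BS97}
Th.~Bauer and T.~Szemberg, \emph{Primitive higher order embeddings of abelian surfaces}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1675--1683.

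\bibitem[BL04]{BL04}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second ed., Grundlehren Math. Wiss., vol. 302, Springer, Berlin, 2004.

\bibitem[BC23]{BC23}
A.~T.~Blomenhofer and A.~Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335.

\bibitem[CC02]{CC02}
L.~Chiantini and C.~Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. \textbf{354} (2002), 151--178.

\bibitem[CC06]{CC06}
L.~Chiantini and C.~Ciliberto, \emph{On the concept of $k$-secant order of a variety}, J. London Math. Soc. (2) \textbf{73} (2006), 436--454.

\bibitem[Cil01]{Cil01}
C.~Ciliberto, \emph{Geometric aspects of polynomial interpolation in more variables and of Waring's problem}, European Congress of Mathematics, Vol.~I (Barcelona, 2000), Progr. Math., vol. 201, Birkh\"auser, Basel, 2001, 289--316.

\bibitem[DHS94]{DHS94}
O.~Debarre, K.~Hulek and J.~Spandaw, \emph{Very ample linear systems on abelian varieties}, Math. Ann. \textbf{300} (1994), 181--202.

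\bibitem[DVL05]{DVL05}
C.~De Volder and A.~Laface, \emph{Linear systems on generic K3 surfaces}, Bull. Belg. Math. Soc. Simon Stevin \textbf{12} (2005), 481--489.

\bibitem[Dra08]{Dra08}
J.~Draisma, \emph{A tropical approach to secant dimensions}, J. Pure Appl. Algebra \textbf{212} (2008), 349--363.

\bibitem[Har66]{Har66}
R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{29} (1966), 5--48.

\bibitem[LP13]{LP13}
A.~Laface and E.~Postinghel, \emph{Secant varieties of Segre--Veronese embeddings of $(\mathbb{P}^1)^r$}, Math. Ann. \textbf{356} (2013), 1455--1470.

\bibitem[Ope26]{Ope26}
OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Ste98]{Ste98}
A.~Steffens, \emph{Remarks on Seshadri constants}, Math. Z. \textbf{227} (1998), 505--510.

\end{thebibliography}

\end{document}
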